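# Low-Stretch Compact Routing Subject to Multiple Vertex Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an undirected graph with $n$ vertices and edge weights in $[1,W]$. We study routing schemes that deliver a message from $s$ to $t$ after a set $D$ of at most $d$ vertices has failed, using only small tables computed before the failures. The stretch of a scheme is the worst ratio between the distance traveled by the message and the distance from $s$ to $t$ in $G-D$.

For every $d$ and every $1\le k\le\log n$, we construct a scheme whose tables, labels and headers have $n^{1/k}\,\mathrm{poly}(d,\log(nW))$ bits each. It has two guarantees:

- If a failure can be detected only from a neighboring vertex, the stretch is $O(k^2(|D|+1))$. Linear dependence on $|D|$ is necessary even with unbounded tables.
- If the source is given the labels of the failed vertices, the stretch is $O(k^2)$.

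Preprocessing takes randomized polynomial time, and with high probability the scheme works for all $s,t,D$ at once. To our knowledge, this is the first compact routing scheme for general graphs with a nontrivial stretch bound under multiple vertex failures. Earlier schemes either handle *edge* failures, with stretch $O(kd^2)$ [Dory and Parter 2021], or handle vertex failures without such a bound [Parter, Petruschka and Pettie 2024].

## 1 Introduction

Routers in a large network have limited memory, and some of them crash. Recomputing all routing tables after each crash is slow, so we would like the old tables to keep delivering messages along short routes. This is the problem of *fault-tolerant compact routing*.

Without failures, the tradeoff between memory and route length has been studied since Peleg and Upfal [PU89]. Thorup and Zwick [TZ01] achieve stretch $O(k)$ with tables of $\tilde O(n^{1/k})$ bits. Chechik et al. [CLPR12] gave a scheme that tolerates two edge failures, and Chechik [Che13] handled any number $d$ of edge failures with tables that grow with the degree. Dory and Parter [DoP21] obtained stretch $O(kd^2)$ under $d$ edge failures, with $\tilde O(d^3n^{1/k})$ bits at every vertex.

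Much less is known when *vertices* fail, since one failure may destroy $n-1$ edges. Parter, Petruschka and Pettie [PPP24] gave a compact scheme that delivers the message whenever $s$ and $t$ remain connected, but it has no nontrivial stretch bound. Distances under vertex failures can be approximated by the oracles of Duan, Gu and Ren [DGR21], and by the recent oracles and labels of Long [Lon26]. These do not tell a router with a small table where to forward a message. As far as we know, low-stretch compact routing under multiple vertex failures has remained open, even if the source knows the failures.

We solve this problem in the standard labeled, fixed-port model. Preprocessing gives each vertex a read-only *table* and a *label*. The source $s$ receives the label of $t$, where $s,t\notin D$. A vertex holding the message sees its own table, the message *header*, and which of its ports lead to failed vertices. It may rewrite the header, and then it forwards the message through a port. The set $D$ does not change during a transmission, and the table of a failed vertex cannot be read. We measure a scheme by:

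- Size, i.e. the maximum number of bits in a table, label or header.
- Stretch: a scheme has stretch $\alpha$ if the message travels at most $\alpha\cdot\delta_{G-D}(s,t)$ in total, including all backtracking.

### 1.1 Our Results

Throughout, $\tilde O$ hides $\mathrm{poly}(\log(nW))$ factors.

**Theorem 1.1 (main).** *For all integers $d\ge1$ and $1\le k\le\log n$, every weighted undirected graph has a routing scheme of size $\tilde O(n^{1/k})\cdot\mathrm{poly}(d)$ that, for every set $D$ of at most $d$ failed vertices, has*

*(a) stretch $O(k^2(|D|+1))$, if the source knows nothing about $D$;*

*(b) stretch $O(k^2)$, if the source is given the labels of $D$.*

*If $s$ and $t$ are disconnected in $G-D$, this is reported at $s$. Forwarding is deterministic. Preprocessing takes expected polynomial time, and with high probability its output is correct for all $s,t,D$ simultaneously.*

For $k=\lfloor\log n\rfloor$, the size is $\mathrm{poly}(d,\log(nW))$ and the stretch in (a) is $O((|D|+1)\log^2n)$. For constant $k$, the stretch in (a) is optimal up to a constant factor, by a known lower bound recalled in Appendix A.

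We have not optimized the polynomial in $d$, which has degree 15. Unlike in [DoP21], our headers also carry a factor $n^{O(1/k)}$. We do not know whether $k^2$ can be replaced by $k$ in the theorem.

### 1.2 A Brief Overview

**The oracle of [DGR21].** Our starting point is the hierarchy of tree covers of Duan, Gu and Ren, which builds on [DP10]. Each level has a set of terminals and a tree cover that also reaches vertices of lower levels. The cover is recomputed about $d$ times, and each time its high-degree vertices are removed and promoted to the next level. For every $D$, one of these versions gives all failures low degree.

It follows that $D$ determines a small set of intermediate vertices, which we call *portals*. A vertex that is close to a failure of no higher level is also close to a portal in $G-D$. Applying this fact to the highest-level vertex of a subpath reduces a query to a shortest path computation in a small graph $H$ on the portals.

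**The "pairwise table" obstacle.** In [DGR21], the edges of $H$ come from structures indexed by pairs of vertices. These take at least quadratic space. We need edges that can be both found and followed with little memory.

**Random subgraphs: A first attempt.** A familiar approach [DK11, WY13, BCC+23] is to sample many subgraphs, build an ordinary structure in each, and use those that avoid $D$. Sampling single vertices preserves only paths with few vertices. Sampling whole trees does better: it preserves any path that lies in $O(1)$ trees without failures. However, the path that leads to a portal in [DGR21] runs inside a tree that does contain a failure.

**Our ideas.** We change what counts as an overloaded vertex. The *spine* of a tree consists of the vertices with many terminals below them, and the rest of the tree falls into *twigs* with few terminals. Suppose that no failure lies on a spine. Then a terminal either shares its twig with a failure, which can afford to list it as a portal, or it reaches the root through an intact twig and an intact spine. Sampling preserves such a path.

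Spines may have too many vertices to be promoted, but each is a union of few paths. We therefore double a *penalty* on every spine vertex and recompute the cover, with penalties added to the lengths. A vertex can be on a spine only $O(\log n)$ times per level, so among $\tilde O(d)$ rounds there is one whose spines all avoid $D$. The total penalty stays small, and we sample the next level in proportion to it.

Exponential penalties are a classical tool [AAP93]. Sampling terminals from a fractional cut and listing the terminals of light subtrees both appear in [Lon26], following [HLRS26].

**On unknown failures.** As in [DoP21], the message tries a route, learns the label of the failure that blocks it, and starts again. We also use their idea of replicating a label among siblings in a tree.

### 1.3 More Related Work

**Special graph classes.** Routing around a set known to the source, as in part (b), is called *forbidden-set routing*. Low-stretch schemes are known for graphs of bounded treewidth [CT07], planar graphs [ACG12] and graphs of bounded doubling dimension [ACGP16].

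**Fault-tolerant labels.** Connectivity labels under vertex failures are studied in [PPP24, LPS25, Lon26]. Distance labels achieve stretch $O(k^4)$ under edge failures [HLRS26] and $O(k^6)$ under vertex failures [Lon26]. Both distance schemes use length-constrained expanders to certify that two large sets remain close, without naming a path between them. In our construction, every edge of $H$ is a path that routers can follow. Appendix B compares the routing schemes.

### 1.4 Notation

Logarithms written $\log$ have base 2. We assume $n\ge3$ and $d\le n$. We write $w(uv)$ for the weight of an edge, $|P|$ for the length of a path, and $\delta_{G'}$ for distance in a graph $G'$. The subpath of $P$ from $u$ to $v$ is $P[u,v]$, and a round bracket excludes that endpoint. Paths and trees are also treated as vertex sets. For a function $\varphi$ on $V$, let $\varphi(X)=\sum_{v\in X}\varphi(v)$.

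A *scale* is a power of two $\rho$ with $1\le\rho<2nW$. There are $\Lambda=O(\log(nW))$ scales, and every $x\in[1,nW]$ has a scale with $x\le\rho<2x$.

For every $D$ with $|D|\le d$ and all $s,t$ connected in $G-D$, fix a shortest path $\pi_{G-D}(s,t)$. The subpaths of these paths are called *relevant*. There are at most $(n+1)^dn^4\le n^{2d+4}$ relevant paths.

In the construction, $k$ is any positive integer with $k=O(\log n)$. We rescale it at the end.

## 2 Tree Covers in a Penalty Hierarchy

### 2.1 Tree Covers and Spines

The only result we use without proof is the following.

**Theorem 2.1 (Awerbuch and Peleg [AP90]).** *Given a graph with at most $n$ vertices and positive edge lengths, and a radius $r>0$, one can compute in polynomial time a collection of rooted subtrees of the graph such that:*

*a) every vertex $z$ has a* home tree *that contains all vertices within distance $r$ of $z$;*

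*b) every tree has weighted depth at most $(2k-1)r$;*

*c) every vertex lies in at most $\omega=O(kn^{1/k})$ trees.*

We fix the parameters
$$\tau=k\Lambda\omega,\qquad L=\lfloor\log(8kn)\rfloor+1,\qquad K=dkL+1,$$
$$\mu=(2d+10)\ln n,\qquad g=\lceil 18\,\tau K\mu\, n^{1/k}\rceil .$$
Thus $\tau=\tilde O(n^{1/k})$, $K=\tilde O(d)$ and $g=\tilde O(d^2n^{2/k})$.

**Definition 2.2.** Let $T$ be a rooted tree, and let $U\subseteq V$ be a set of *terminals*. The *spine* of $T$, written $\mathrm{Spine}(T)$, is the set of vertices whose subtree contains more than $g$ terminals. The components of $T-\mathrm{Spine}(T)$ are the *twigs* of $T$.

The spine is closed under taking ancestors. Hence each twig is the whole subtree of its top vertex and has at most $g$ terminals. The path from a vertex to the root uses only that vertex's twig, if it has one, and the spine. If the spine is empty, then $T$ is a single twig.

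For a *penalty* $\varphi:V\to\mathbb R_{>0}$ and a scale $\rho$, give each edge of $G$ the length
$$\ell(uv)=\frac{w(uv)}{\rho}+\frac{\varphi(u)+\varphi(v)}2 .$$
Let $\mathcal T(\varphi,\rho)$ be the cover of Theorem 2.1 for these lengths and radius $2$. Its trees have $\ell$-depth at most $4k$. The notation $|P|$ always refers to the original weights.

**Lemma 2.3.** *For any terminal set $U$, the cover $\mathcal T(\varphi,\rho)$ satisfies the following.*

*a) In each tree, the path from any vertex to the root has length at most $4k\rho$.*

*b) If a path $Q$ has $|Q|\le\rho$ and $\varphi(Q)\le1$, then for every $z\in Q$, the home tree of $z$ contains all vertices of $Q$.*

*c) Every spine vertex has penalty at most $8k$, and $\sum_T\varphi(\mathrm{Spine}(T))\le 8k\omega|U|/g$.*

*Proof.* Part a) holds because $w(uv)\le\rho\,\ell(uv)$. Part b) holds because $\ell(Q)\le|Q|/\rho+\varphi(Q)\le2$.

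For c), let $v\in\mathrm{Spine}(T)$. Its subtree has at least $g+1\ge2$ vertices, so $v$ has a child. The path from the root to this child has at least one edge, so each of its vertices contributes at least half of its penalty to the $\ell$-length. That length is at most $4k$. Therefore the path from the root to $v$ has total penalty at most $8k$.

The spine is the union of the root paths of those spine vertices that have no child on the spine. These vertices have disjoint subtrees, each with more than $g$ terminals. Hence
$$\varphi(\mathrm{Spine}(T))\le 8k\,|U\cap T|/g .$$
We sum over $T$, using that each terminal lies in at most $\omega$ trees. ∎

### 2.2 The Penalty Hierarchy

**Algorithm 1** (building the hierarchy). Set $U_1=V$. For each level $i=1,2,\dots$:

1. Set $\varphi(v)=1/n$ for all $v\in V$.
2. For each round $j=1,\dots,K$:
   - For every scale $\rho$, let $\mathcal T_{i,j,\rho}=\mathcal T(\varphi,\rho)$, with terminal set $U_i$.
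   - Then double $\varphi(v)$, once, for every $v$ on the spine of at least one of these trees.
3. Let $\varphi_i$ be the current penalty.
4. If $|U_i|\le g$, set $p=i$ and $U_{p+1}=\emptyset$, and halt.
5. Form $U_{i+1}$ by taking each $v\in V$ independently with probability $\min\{1,\mu\varphi_i(v)\}$. Repeat this trial until $|U_{i+1}|\le|U_i|/n^{1/k}$.

The sets $U_i$ need not be nested. The *level* $l(v)$ of a vertex is the largest $i$ with $v\in U_i$.

**Lemma 2.4 (Hierarchy Depth).** *Each trial in Step 5 succeeds with probability at least $1/2$, and $p\le k$.*

*Proof.* Doubling raises $\varphi(V)$ by the penalty of the doubled vertices. By Lemma 2.3 c), one round adds at most $\Lambda\cdot8k\omega|U_i|/g=8\tau|U_i|/g$. Step 5 is reached only if $|U_i|>g$, and then
$$\varphi_i(V)\le1+\frac{8\tau K|U_i|}g\le\frac{9\tau K|U_i|}g .$$
The expected size of a trial is thus at most $\mu\varphi_i(V)\le|U_i|/(2n^{1/k})$, and Markov's inequality gives the first claim. If level $k$ is reached, then $|U_k|\le n^{1/k}\le g$, so the algorithm halts there. ∎

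**Lemma 2.5.** *With high probability, for every $i\le p$, every relevant path $Q$ that avoids $U_{i+1}$ has $\varphi_i(Q)\le1$.*

*Proof.* At level $p$ there are at most $g$ terminals, so all spines are empty. Then $\varphi_p\equiv1/n$, and every simple path has penalty at most 1.

Now condition on the execution up to Step 5 of a level $i$. If $\varphi_i(Q)>1$, one trial misses $Q$ with probability at most $e^{-\mu}$. By Lemma 2.4, the accepted trial misses $Q$ with probability at most $2e^{-\mu}$. A union bound over levels and relevant paths gives failure probability at most $2k\,n^{2d+4}e^{-\mu}=2kn^{-6}$. ∎

From now on we assume that the conclusion of Lemma 2.5 holds.

The *trees of round $j$* are the trees of $\mathcal T_{i,j,\rho}$ over all $i$ and $\rho$. Each vertex lies in at most $p\Lambda\omega\le\tau$ of them. The *backbone* $B_j$ is the union of their spines.

**Lemma 2.6.** *For every $D$ with $|D|\le d$, there is a round $j$ with $B_j\cap D=\emptyset$.*

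*Proof.* Fix a vertex $v$ and a level. In the $m$-th round of this level in which $v$ is on a spine, its penalty before doubling is $2^{m-1}/n$. This is at most $8k$ by Lemma 2.3 c), so $m\le L$. Hence $v$ belongs to at most $kL$ backbones, and $D$ meets at most $dkL<K$ of them. ∎

We call such a round *good* for $D$.

## 3 A Structural Theorem

This section shows that any shortest path under failures can be approximated by paths between portals, each lying in a precomputed subgraph without failures.

**Definition 3.1.** The set $\Pi(v)$ of *portals* of $v$ consists of

- the vertex $v$ itself;
- the root of every tree of the hierarchy that contains $v$;
- all terminals of every twig that contains $v$.

We write $\Pi(D)=\bigcup_{f\in D}\Pi(f)$.

A vertex lies in at most $K\tau$ trees, so $|\Pi(v)|\le1+K\tau(g+1)=\tilde O(d^3n^{3/k})$.

**Theorem 3.2.** *In polynomial time one can sample a family $\mathcal S$ of $\tilde O(d^5n^{3/k})$ subsets of $V$ such that, with high probability, the following holds. For every $D$ with $|D|\le d$ and all $s,t$ connected in $G-D$, there are vertices $s=h_0,h_1,\dots,h_m=t$ in $\{s,t\}\cup\Pi(D)$ and sets $S_1,\dots,S_m\in\mathcal S$, all disjoint from $D$, with*
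$$\sum_{a=1}^m\delta_{G[S_a]}(h_{a-1},h_a)\le65k\cdot\delta_{G-D}(s,t).$$

### 3.1 The Family of Subgraphs

**Definition 3.3.** The *regions* of round $j$ are the singletons $\{v\}$ for $v\in V$, the vertex sets of the trees of round $j$, and the vertex sets of their twigs. Given $D$, a region is *intact* if it is disjoint from $D$.

Each vertex lies in at most $2\tau+1$ regions of a round. Put $y=d(2\tau+1)+1$. Then a round has at most $ny$ regions, and at most $y-1$ of them meet $D$.

**Lemma 3.4.** *In polynomial time one can sample a family $\mathcal S$ of $\tilde O(d^5n^{3/k})$ sets such that, with high probability, the following holds. For every $D$ with $|D|\le d$, every round $j$ good for $D$, and any intact regions $X_1,X_2,X_3$ of round $j$, some $S\in\mathcal S$ satisfies*
$$B_j\cup X_1\cup X_2\cup X_3\subseteq S\subseteq V\setminus D .$$

*Proof.* For each round $j$ we draw $M$ independent sets. To draw one, select each region of round $j$ independently with probability $1/y$, and take the union of $B_j$ and the selected regions.

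Fix $D,j,X_1,X_2,X_3$. A draw for round $j$ works if it selects $X_1,X_2,X_3$ and selects no region that meets $D$. This has probability at least
$$y^{-3}(1-1/y)^{y-1}\ge 1/(ey^3).$$
There are at most $N=K(n+1)^d(ny)^3$ choices of $D,j,X_1,X_2,X_3$. With $M=\lceil ey^3\ln(n^5N)\rceil$, all of them are served except with probability $n^{-5}$. Finally, $|\mathcal S|\le KM=\tilde O(d^2y^3)=\tilde O(d^5n^{3/k})$. ∎

### 3.2 Reaching a Portal

Fix $D$, a round $j$ good for $D$, and distinct vertices $s,t$ connected in $G-D$. Let $P=\pi_{G-D}(s,t)$. In the rest of this section, all regions belong to round $j$.

**Definition 3.5.** An *access path* of a vertex $z\notin D$ is a path from $z$ to a vertex of $\{s,t\}\cup\Pi(D)$ that is contained in $B_j\cup X$ for some intact region $X$. Let $c(z)$ be the minimum length of an access path of $z$, or $+\infty$ if there is none.

Singletons are regions, so $c(z)=0$ whenever $z$ is $s$, $t$, or a surviving vertex of $\Pi(D)$. The next lemma is our counterpart of the key lemma of [DGR21], which leads from a vertex near a failure to an intermediate vertex.

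**Lemma 3.6.** *Suppose that $T\in\mathcal T_{i,j,\rho}$ contains a failed vertex. Then every $z\in(T\cap U_i)\setminus D$ has $c(z)\le4k\rho$.*

*Proof.* There are two cases.

- If $z$ lies in a twig of $T$ that contains some $f\in D$, then $z\in\Pi(f)$, so $c(z)=0$.
- Otherwise $z$ lies on the spine or in an intact twig. Let $X$ be $\{z\}$ or that twig, respectively. The tree path from $z$ to the root is contained in $B_j\cup X$. The root is in $\Pi(D)$ because $T$ contains a failure. So this is an access path, and its length is at most $4k\rho$ by Lemma 2.3 a). ∎

Call a subpath of $P$ *clean* if it is empty or all its vertices lie in one intact region. Otherwise call it *dirty*. Subpaths of clean paths are clean.

**Lemma 3.7.** *Every dirty subpath $Q$ of $P$ contains a vertex $z$ with $c(z)\le8k|Q|$.*

*Proof.* A single vertex of $P$ is clean, so $|Q|\ge1$. Choose a scale with $|Q|\le\rho<2|Q|$. Let $z$ be a vertex of highest level on $Q$, and let $i=l(z)$.

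The path $Q$ is relevant and avoids $U_{i+1}$, so $\varphi_i(Q)\le1$ by Lemma 2.5. Penalties only grow within a level. Hence $Q$ also had penalty at most 1 when $\mathcal T_{i,j,\rho}$ was built. By Lemma 2.3 b), the home tree $T$ of $z$ in that cover contains all vertices of $Q$.

Since $Q$ is dirty, $T$ contains a failure. As $z\in U_i$, Lemma 3.6 gives $c(z)\le4k\rho\le8k|Q|$. ∎

### 3.3 Decomposing a Shortest Path

We now cut $P$ into clean parts at vertices whose total access cost is small.

**Lemma 3.8.** *There is a set $Z$ of vertices of $P$, containing $s$ and $t$, that meets every dirty subpath of $P$ and satisfies $\sum_{z\in Z}c(z)\le32k|P|$.*

*Proof.* Put $x_0=s$. Given $x_a\ne t$, let $x_{a+1}$ be the first vertex after $x_a$ for which $P(x_a,x_{a+1}]$ is dirty, or $t$ if there is no such vertex. The sequence ends with $x_q=t$. By construction:

1. $P(x_{a-1},x_a)$ is clean for $1\le a\le q$;
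2. $P(x_{a-1},x_a]$ is dirty for $1\le a<q$.

For $0<a<q$, let $\lambda_a=|P[x_{a-1},x_{a+1}]|$. Among the vertices $z$ with $c(z)\le8k\lambda_a$, put into $Z$ the last one on $P[s,x_a]$ and the first one on $P[x_a,t]$. Both exist, since $c(s)=c(t)=0$. Also put $s$ and $t$ into $Z$. Each edge of $P$ is counted in at most two of the $\lambda_a$, so
$$\sum_{z\in Z}c(z)\le16k\sum_a\lambda_a\le32k|P| .$$

It remains to show that $Z$ meets every inclusion-minimal dirty subpath $Q$. We may assume that $Q$ contains neither $s$ nor $t$. By property 1, $Q$ contains some $x_a$, and then $0<a<q$.

If $Q$ contained $x_{a-1}$, then $P(x_{a-1},x_a]$ would be a smaller dirty subpath by property 2. If $Q$ contained $x_{a+1}$, then $a+1<q$, and $P(x_a,x_{a+1}]$ would be a smaller dirty subpath. Thus $Q$ lies within $P(x_{a-1},x_{a+1})$, and $|Q|\le\lambda_a$.

By Lemma 3.7, some $z\in Q$ has $c(z)\le8k\lambda_a$. One of the two vertices chosen for index $a$ therefore lies between $z$ and $x_a$, inclusive. That vertex is on $Q$. ∎

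*Proof of Theorem 3.2.* Take $\mathcal S$ from Lemma 3.4. The case $s=t$ is trivial. Otherwise list $Z$ along $P$ as $s=z_0,z_1,\dots,z_m=t$. Let $A_a$ be a shortest access path of $z_a$, and let $h_a$ be its last vertex. Then $h_0=s$ and $h_m=t$.

For $1\le a\le m$, consider the walk from $h_{a-1}$ to $h_a$ that follows $A_{a-1}$ backwards, then $P[z_{a-1},z_a]$, then $A_a$. The subpath $P(z_{a-1},z_a)$ avoids $Z$, so it is clean. The whole walk therefore lies in the union of $B_j$ and at most three intact regions. By Lemma 3.4, it is a walk in $G[S_a]$ for some $S_a\in\mathcal S$ disjoint from $D$.

The total length of these walks is at most
$$|P|+2\sum_{z\in Z}c(z)\le(64k+1)|P|\le65k|P| .\qquad∎$$

## 4 An $O(k^2(|D|+1))$-Stretch Routing Scheme

We now turn Theorem 3.2 into a routing scheme. Only the family $\mathcal S$ and the portal sets are kept from the previous sections.

### 4.1 Data Structure

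**Routing trees.** For each $S\in\mathcal S$ and each scale $\rho$, apply Theorem 2.1 to $G[S]$, with the original weights and radius $\rho$. We call the resulting trees the *routing trees of $S$*. Each gets an identifier and the *price* $4k\rho$, which bounds its diameter. A vertex lies in at most $|\mathcal S|\Lambda\omega=\tilde O(d^5n^{4/k})$ routing trees.

Choosing the scale with $\delta_{G[S]}(u,v)\le\rho<2\delta_{G[S]}(u,v)$ gives the following.

**Observation 4.1.** *If $u\ne v$ are connected in $G[S]$, then some routing tree of $S$ contains both and has price at most $8k\,\delta_{G[S]}(u,v)$.*

**Addresses.** Within a routing tree $R$ we use heavy-light routing [TZ01, FG01]. Each non-leaf vertex designates one child with the largest subtree as *heavy*. Edges to its other children are *light*. A path from the root has at most $\log n$ light edges.

Order the children $v_1,v_2,\dots$ of each vertex $u$ by nondecreasing $w(uv_i)$. For $i>d$, the *keepers* of $v_i$ are $v_{i-d},\dots,v_{i-1}$. The first $d$ children have no keepers. In $R$, each vertex is a keeper of at most $d$ siblings.

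The *address* of a vertex $b$ in $R$ consists of its preorder number and one record for each light edge $(u,v)$ on the path from the root to $b$. The record holds the names of $u$ and $v$, and the ports of $u$ that lead to $v$ and to the keepers of $v$. An address has $\tilde O(d)$ bits.

**Labels.** The label of $v$ stores:

- the name of $v$, and the indices of the sets in $\mathcal S$ that contain $v$;
- for each $h\in\Pi(v)$, the name of $h$ and a list of the routing trees containing $h$. Each entry gives the tree's identifier and price, the index of its set $S$, and the address of $h$ in it.

A label has $\tilde O(d^3n^{3/k}\cdot d^5n^{4/k}\cdot d)=\tilde O(d^9n^{7/k})$ bits.

**Tables.** The table of $u$ stores the label of $u$. For each routing tree $R$ containing $u$, it also stores:

- the identifier of $R$ and the preorder interval of the subtree of $u$;
- the ports and labels of its parent, its heavy child and its first $d$ children;
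- the labels of the siblings of which $u$ is a keeper.

This is $O(d)$ labels per tree, so a table has $\tilde O(d^{15}n^{11/k})$ bits.

### 4.2 Routing Algorithm

**Moving in one tree.** Suppose that $u$ must forward the message toward $b\ne u$ in $R$, and the header holds the address of $b$. If $b$ is outside the subtree of $u$, the next vertex is the parent. Otherwise, if the address records a light edge from $u$ to a child, that child is next. Otherwise the heavy child is next. This rule follows the unique path from $u$ to $b$ in $R$.

**Lemma 4.2.** *If the next vertex is a failure $f$, then the message can obtain the label of $f$ and be back at $u$ after traveling at most $2w(uf)$.*

*Proof.* If $f$ is the parent, the heavy child or one of the first $d$ children of $u$, its label is in the table of $u$.

Otherwise $(u,f)$ is a light edge on the path from the root to $b$, and the address of $b$ lists the ports to the $d$ keepers of $f$. Since $f\in D$, at most $d-1$ keepers have failed. The message visits a surviving keeper, copies the label of $f$, and returns through the keeper's parent port. By the ordering of the children, the edge it uses has weight at most $w(uf)$. ∎

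**The auxiliary graph.** The header holds the labels of $s$, of $t$, and of the set $D'\subseteq D$ of failures known so far. These labels determine the following graph.

**Definition 4.3 (Graph $H$).** The graph $H(D')$ has vertex set $\{s,t\}\cup\Pi(D')$. For every $S\in\mathcal S$ disjoint from $D'$ and every routing tree $R$ of $S$, each pair of vertices of $H(D')$ that lie in $R$ is joined by an edge. The edge is tagged with $R$, and its weight is the price of $R$.

**Algorithm 2** (routing from $s$ to $t$). Initially $D'=\emptyset$ in setting (a), and $D'=D$ in setting (b).

1. At $s$, compute a shortest $s$-$t$ path in $H(D')$, called the *plan*. If there is none, report that $t$ is unreachable and stop.
2. Follow the edges of the plan in order, moving between the endpoints of each edge in its tagged tree. Stop on reaching $t$.
3. If a failure $f$ blocks the way, obtain its label by Lemma 4.2 and add $f$ to $D'$. Return to $s$ along the traversed part of the plan, and go to Step 1.

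The return trip uses the same forwarding rule, since the header has addresses for both endpoints of every edge of the plan. Tree paths are unique, so it visits only surviving vertices that the message has already passed.

The header holds at most $d+2$ labels, the plan, a position in the plan, and $O(\log n)$ bits of control state. This is $\tilde O(d^{10}n^{7/k})$ bits.

### 4.3 Proof of Correctness

**Lemma 4.4.** *If $s$ and $t$ are connected in $G-D$, then for every $D'\subseteq D$,*
$$\delta_{H(D')}(s,t)\le520k^2\,\delta_{G-D}(s,t).$$

*Proof.* Apply Theorem 3.2 to $D'$. By Observation 4.1, whenever $h_{a-1}\ne h_a$, these two vertices are joined in $H(D')$ by an edge of weight at most $8k\,\delta_{G[S_a]}(h_{a-1},h_a)$. Therefore
$$\delta_{H(D')}(s,t)\le8k\cdot65k\cdot\delta_{G-D'}(s,t)\le520k^2\,\delta_{G-D}(s,t).\qquad∎$$

**Theorem 4.5.** *If $s$ and $t$ are connected in $G-D$, Algorithm 2 delivers the message with stretch at most $520k^2(2|D|+1)$ in setting (a), and at most $520k^2$ in setting (b). Otherwise it reports that $t$ is unreachable.*

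*Proof.* The trees used by a plan avoid $D'$, so every blocked attempt finds a new failure. Hence at most $|D|$ attempts are blocked in setting (a), and none in setting (b). The algorithm therefore terminates. If $s$ and $t$ are disconnected, it can only do so in Step 1.

Suppose they are connected, and put $\Delta=520k^2\delta_{G-D}(s,t)$. By Lemma 4.4, Step 1 always finds a plan of weight at most $\Delta$. Prices bound tree diameters, so the walk described by the plan has length at most $\Delta$.

Consider an attempt that is blocked at an edge $uf$ after traveling a distance $x$. Then $x+w(uf)\le\Delta$. Including the visit to a keeper and the return to $s$, the attempt costs at most $2x+2w(uf)\le2\Delta$. The final attempt costs at most $\Delta$. Summing over the attempts proves both bounds. ∎

The only random events used are those of Lemmas 2.5 and 3.4, and each covers all failure sets at once. Preprocessing computes polynomially many tree covers and samples, and by Lemma 2.4 it makes at most two trials per level in expectation. It never enumerates failure sets.

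Running the construction with $11k$ in place of $k$ proves Theorem 1.1, with
$$\begin{array}{rl}
\text{table size}&\tilde O(d^{15}n^{1/k}),\\
\text{label and header size}&\tilde O(d^{10}n^{1/k}),\\
\text{stretch}&O(k^2(|D|+1))\text{ in (a), and }O(k^2)\text{ in (b).}
\end{array}$$

## References

- [AAP93] B. Awerbuch, Y. Azar, S. Plotkin. Throughput-competitive on-line routing. FOCS 1993.
- [ACG12] I. Abraham, S. Chechik, C. Gavoille. Fully dynamic approximate distance oracles for planar graphs via forbidden-set distance labels. STOC 2012.
- [ACGP16] I. Abraham, S. Chechik, C. Gavoille, D. Peleg. Forbidden-set distance labels for graphs of bounded doubling dimension. ACM Trans. Algorithms, 2016.
- [AP90] B. Awerbuch, D. Peleg. Sparse partitions. FOCS 1990.
- [BCC+23] D. Bilò, S. Chechik, K. Choudhary, S. Cohen, T. Friedrich, S. Krogmann, M. Schirneck. Approximate distance sensitivity oracles in subquadratic space. STOC 2023.
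- [Che13] S. Chechik. Fault-tolerant compact routing schemes for general graphs. Information and Computation, 2013.
- [CLPR12] S. Chechik, M. Langberg, D. Peleg, L. Roditty. $f$-sensitivity distance oracles and routing schemes. Algorithmica, 2012.
- [CT07] B. Courcelle, A. Twigg. Compact forbidden-set routing. STACS 2007.
- [DGR21] R. Duan, Y. Gu, H. Ren. Approximate distance oracles subject to multiple vertex failures. SODA 2021. arXiv:2002.06812.
- [DK11] M. Dinitz, R. Krauthgamer. Fault-tolerant spanners: better and simpler. PODC 2011.
- [DoP21] M. Dory, M. Parter. Fault-tolerant labeling and compact routing schemes. PODC 2021. arXiv:2106.00374.
- [DP10] R. Duan, S. Pettie. Connectivity oracles for failure prone graphs. STOC 2010.
- [FG01] P. Fraigniaud, C. Gavoille. Routing in trees. ICALP 2001.
- [HLRS26] B. Haeupler, Y. Long, A. Roeyskoe, T. Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.
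- [Lon26] Y. Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.
- [LPS25] Y. Long, S. Pettie, T. Saranurak. Connectivity labeling schemes for edge and vertex faults via expander hierarchies. SODA 2025. arXiv:2410.18885.
- [PPP24] M. Parter, A. Petruschka, S. Pettie. Connectivity labeling and routing with multiple vertex failures. STOC 2024. arXiv:2307.06276.
- [PU89] D. Peleg, E. Upfal. A trade-off between space and efficiency for routing tables. J. ACM, 1989.
- [TZ01] M. Thorup, U. Zwick. Compact routing schemes. SPAA 2001.
- [Wes08] S. Westphal. A note on the $k$-Canadian traveller problem. Information Processing Letters, 2008.
- [WY13] O. Weimann, R. Yuster. Replacement paths and distance sensitivity oracles via fast matrix multiplication. ACM Trans. Algorithms, 2013.

## Appendix A. The Lower Bound for Unknown Failures

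This is the vertex version of an example from [Wes08, DoP21]. Join $s$ and $t$ by $d+1$ paths $s,a_i,b_i,t$, with edge weights $W,1,1$. All but one of the vertices $b_i$ will fail, so the surviving distance is $W+2$.

The message learns the status of $b_i$ only by visiting $a_i$. Against deterministic forwarding, fail the $b_i$ belonging to the first $d$ distinct vertices $a_i$ that the message visits. It then travels at least $(2d+1)W$, whatever the tables contain. The stretch is at least $(2d+1)W/(W+2)$, which tends to $2d+1$ as $W$ grows.

## Appendix B. Additional Tables

Table 1: Compact routing schemes for general undirected graphs.

| failure | # faults | table size | stretch | ref |
|---|---|---|---|---|
| none | 0 | $\tilde O(n^{1/k})$ | $O(k)$ | [TZ01] |
| edge | 2 | $\tilde O(n^{1+1/k})$ in total | $O(k)$ | [CLPR12] |
| edge | $d$ | $\tilde O(\deg(v)\,n^{1/k})$ | $O(kd^2(d+\log^2n))$ | [Che13] |
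| edge | $d$ | $\tilde O(d^3n^{1/k})$ | $O(kd^2)$ | [DoP21] |
| vertex | $d$ | $\mathrm{poly}(d,\log n)$ | no nontrivial bound | [PPP24] |
| vertex, unknown to the source | $d$ | $\tilde O(n^{1/k})\,\mathrm{poly}(d)$ | $O(k^2d)$ | this paper |
| vertex, known to the source | $d$ | $\tilde O(n^{1/k})\,\mathrm{poly}(d)$ | $O(k^2)$ | this paper |
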